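\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{statement}{Statement}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}

\title{A lower bound for Koksma's exponent of real and complex transcendental numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $w_n^*(\xi)$ be the exponent of approximation to a transcendental number $\xi$ by algebraic numbers of degree at most $n$. Wirsing's conjecture implies that Koksma's exponent $w^*(\xi)=\limsup w_n^*(\xi)/n$ of a real $\xi$ is at least $1$; the corresponding value for non-real $\xi$ is $\frac12$. We prove that $w^*(\xi)\ge\frac78$ in the real case and $w^*(\xi)\ge\frac7{16}$ in the non-real case. This improves the constants $0.765\ldots$ of A.~Po\"els and $\frac14$ of E.~Wirsing. For any smaller constant, a suitable degree occurs in every interval $[n,Kn]$, with $K$ independent of $n$ and $\xi$. The proof combines a new inequality of resultant type for lattices of polynomials with a maximum principle in which the degree and the height vary together.
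\end{abstract}

\section{Introduction}

A basic question about a transcendental number $\xi\in\C$ is for which $w$ the inequality
\begin{equation}\label{eq:def}
|\xi-\al|<H(\al)^{-w-1}
\end{equation}
has infinitely many solutions in algebraic numbers $\al$ of degree at most $n$. Here $H(P)$ is the largest absolute value of the coefficients of a polynomial $P$, and $H(\al)$ is the height of the minimal polynomial of $\al$ over $\Z$. The supremum of such $w$ is denoted by $w_n^*(\xi)$. For real $\xi$ it does not change if $\al$ is required to be real \cite[Chapter 3]{Bug04}. Koksma's classification of transcendental numbers \cite{Kok39} is based on the quantity
\[
w^*(\xi)=\limsup_{n\to\infty}\frac{w_n^*(\xi)}{n}.
\]

Put $\ka=1$ if $\xi$ is real and $\ka=2$ otherwise. By the work of V.~Sprind\v zuk \cite{Spr69}, we have $\ka(w_n^*(\xi)+1)=n+1$ for almost all real and almost all complex $\xi$. E.~Wirsing \cite{Wir61} asked whether $w_n^*(\xi)\ge n$ for every real transcendental $\xi$. He proved the lower bounds $(n+1)/2$ for real $\xi$ and $n/4$ for non-real $\xi$, so that $\ka w^*(\xi)\ge\frac12$ in both cases. H.~Davenport and W.~Schmidt \cite{DS67} answered his question for $n=2$. For large $n$ the known bounds kept the form $n/2+O(1)$ for sixty years (see \cite{Tsi07}), until the following theorem of D.~Badziahin and J.~Schleischitz.

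\begin{theorem}[{\cite{BS21}}]
For every real transcendental $\xi$ we have $w_n^*(\xi)>n/\sqrt3$ for $n\ge4$, and $w^*(\xi)\ge0.6408\ldots$
\end{theorem}

\noindent Both constants were then improved by A.~Po\"els.

\begin{theorem}[{\cite{Poe25}}]
For every real transcendental $\xi$ and every $n\ge2$ we have $w_n^*(\xi)\ge n/(2-\log2)$. In particular, $w^*(\xi)\ge0.765\ldots$
\end{theorem}

A.~Dixit \cite{Dix26} has obtained the same constant for $p$-adic numbers. For non-real numbers we know of no improvement of Wirsing's factor $\frac14$. Our result covers the real and non-real cases together.

\begin{theorem}\label{th:main}
For every $c<\frac78$ there is an integer $K=K(c)$ with the following property. For every transcendental $\xi\in\C$ and every integer $n\ge1$ there is an integer $m$ such that
\[
n\le m\le Kn,\qquad w_m^*(\xi)\ge cm/\ka .
\]
In particular, $w^*(\xi)\ge\frac78$ if $\xi$ is real, and $w^*(\xi)\ge\frac7{16}$ if $\xi$ is not real.
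\end{theorem}

Since $w_m^*(\xi)$ is non-decreasing in $m$, it follows that for each $c<\frac78$ the degrees with $w_m^*(\xi)\ge cm/\ka$ have positive lower density. Theorem \ref{th:main} falls short of Wirsing's conjecture in two ways: the constant is $\frac78$ rather than $1$, and the bound is not proved for every individual degree.

The method is as follows. If $\xi$ has no good algebraic approximations, then every integer polynomial that is small at $\xi$ also has a small derivative there. Po\"els \cite{Poe24,Poe25} exploits this through generalized resultants, that is, determinants formed from multiples of many such polynomials. He uses the fact that the codimension of the space of multiples drops by at least one each time the degree is raised. We show that the gain from the derivative can be counted twice (Statement \ref{st:local}). As long as the codimension drops by two or more, this is automatic. Once it drops by only one, the orthogonal space is spanned by the shifts of a single vector, and we study this vector directly. Shifts of a dual vector were used earlier in \cite{DS69,Lau03,BS21}, and the idea of comparing two degrees in order to bound $w^*(\xi)$ appears in \cite{BS21}.

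We apply the new inequality at an extremal choice of the degree, the height and the precision, and find that the small polynomials there have a common divisor which is unusually small at $\xi$. The proof ends, as Wirsing's does, with the resultant of two such polynomials.

We use the following notation. The constants in $O(\cdot)$, $\ll$ and $\asymp$ may depend on $\xi$, on $c$ and on an upper bound for the degrees, but never on the heights. We write $a_+=\max\{a,0\}$. For a non-zero $P\in\Z[x]$ and for $\al\ne\xi$ we put
\[
h(P)=\log H(P),\qquad \tau(P)=\ka\log\frac{H(P)}{|P(\xi)|},\qquad d(\al)=\ka\Big(\log\frac1{|\xi-\al|}\Big)_+ ,
\]
and we let $d(P)$ be the maximum of $d(\al)$ over the roots of $P$ (zero if $P$ is constant). The space of real polynomials of degree less than $N$ is $V_N$, its lattice of integer polynomials is $\Lambda_N$, and $\|P\|$ is the Euclidean norm of the vector of coefficients.

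\section{Auxiliary statements}

\begin{lemma}[{\cite[Appendix A]{Bug04}}]\label{lm:height}
The height of a non-zero polynomial of bounded degree is within a bounded factor of its Mahler measure.
\end{lemma}

\noindent Consequently $h$ and $\tau$ are additive on products up to $O(1)$, and $\tau(P)=\sum d(\al)+O(1)$, where $\al$ runs over the roots of $P$ with multiplicity.

Estimates like the next one go back to \cite{Wir61}. Related ones are derived from the Sylvester determinant of the shifted polynomials in \cite{Tis00} and, for unequal degrees and heights, in \cite{KV18}.

\begin{lemma}\label{lm:res}
Let $P,Q\in\Z[x]$ be non-zero and without common roots. Let $b,w\ge0$ and $0\le D'\le D$. Suppose that, up to $O(1)$,
\[
d(P)\le D,\qquad \tau(P)\ge D+b,\qquad d(Q)\le D',\qquad \tau(Q)\ge w .
\]
Then
\[
\min\{2w,\ 2w+b-D',\ w+2b\}\le h(P)\deg Q+h(Q)\deg P+O(1).
\]
\end{lemma}

\begin{proof}
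Let $d_i$ and $d_j'$ be the values of $d$ at the roots of $P$ and $Q$. The resultant is a non-zero integer. Write it as a product of differences of roots, and use the pairs of roots near $\xi$ and, if $\ka=2$, the conjugate pairs. This gives
\[
\sum_{i,j}\min\{d_i,d_j'\}\le h(P)\deg Q+h(Q)\deg P+O(1).
\]
We now omit the terms $O(1)$. Decreasing the $d'_j$, we may assume that $\sum d_j'=w$. For $0\le d\le D$ we have
\[
\sum_i\min\{d_i,d\}\ge\min\{2d,d+b\}=2d-(d-b)_+,
\]
as one sees by considering whether none, one or several of the $d_i$ exceed $d$. In the same way $\sum_j(d_j'-b)_+\le\max\{0,D'-b,w-2b\}$. Summation over $d=d_j'$ proves the lemma.
\end{proof}

Let $\Lambda$ be a lattice in a Euclidean space $V$ of dimension $N$, with successive minima $e^{\ell_1}\le\dots\le e^{\ell_N}$. For a real number $h$, which we call the level, put
\[
\theta=\sum_i(h-\ell_i)_+,\qquad \delta=\sum_i(\ell_i-h)_+ .
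\]
The dual space $V^*$ carries the dual norm $\|\cdot\|^*$ and the dual lattice $\Lambda^*$. The determinant of a rational subspace of $V$ or $V^*$ is that of its lattice points. For a rational subspace $Y\subseteq V^*$ put
\[
\chi(Y)=-h\dim Y-\log\det Y .
\]
Parts (a) and (b) below follow at once from Minkowski's second theorem and Mahler's relation $\ell_i^*=-\ell_{N+1-i}+O(1)$ for the minima of $\Lambda^*$.

\begin{lemma}[{\cite[Chapter VIII]{Cas59}, \cite[\S1]{Gra84}}]\label{lm:lat}
The following hold with constants depending only on $N$.
\begin{enumerate}
\item[(a)] $\delta-\theta=\log\det\Lambda-Nh+O(1)$.
\item[(b)] $\chi(Y)\le\delta+O(1)$ for all $Y$. If $Y$ is spanned by the vectors $\la\in\Lambda^*$ with $\|\la\|^*\le e^{-h'}$, then $\chi(Y)=\delta+O(1+|h'-h|)$.
\item[(c)] For rational subspaces $J,J'\subseteq V$ we have $\det J^\perp=\det J/\det\Lambda$ and
\[
\det(J+J')\det(J\cap J')\le\det J\det J'.
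\]
\end{enumerate}
\end{lemma}

We apply this to $\Lambda_N$, $N\ge4$, with norms of the form
\begin{equation}\label{eq:gennorm}
\big(\|P\|^2+X_1^2|L_1(P)|^2+X_2^2|L_2(P)|^2\big)^{1/2}.
\end{equation}
Here $L_1,L_2$ are linear forms in $P(\xi),P'(\xi)$ with coefficients in $\R(\xi)$ and determinant $\pm1$, such that $|P(\xi)|+|P'(\xi)|\ll X_1|L_1(P)|+X_2|L_2(P)|$. The map $P\mapsto(P(\xi),P'(\xi))$ sends $V_N$ onto $\R(\xi)^2$, so for such a norm
\begin{equation}\label{eq:det}
\det\Lambda_N\asymp(X_1X_2)^\ka .
\end{equation}
The main example is
\[
\|P\|_{t,b}=\big(\|P\|^2+e^{2t/\ka}|P(\xi)|^2+e^{2b/\ka}|P'(\xi)|^2\big)^{1/2},\qquad 0\le b\le t .
\]
For it $\|(x-s)P\|_{t,b}\asymp\|P\|_{t,b}$ whenever $s$ is a bounded integer. Every $\la\in V_N^*$ can be written as
\begin{equation}\label{eq:dual}
\la(P)=\operatorname{Re}\big(\la_0P(\xi)+\la_1P'(\xi)\big)+O(\|\la\|^*\|P\|),\qquad |\la_0|\le e^{t/\ka}\|\la\|^*,\quad|\la_1|\le e^{b/\ka}\|\la\|^*,
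\end{equation}
with $\la_0,\la_1\in\R(\xi)$. We denote by $\theta(N,h,t)$ and $\delta(N,h,t)$ the values of $\theta$ and $\delta$ for $\Lambda_N$ with the norm $\|\cdot\|_{t,0}$ at level $h$. They are continuous in $h$ and $t$, and
\begin{equation}\label{eq:RR}
\delta(N,h,t)-\theta(N,h,t)=t-Nh+O(1).
\end{equation}
For a linear form $\la$ and a polynomial $U$ we write $U\la$ for the form $P\mapsto\la(UP)$.

\begin{lemma}\label{lm:convex}
Fix the norm $\|\cdot\|_{t,b}$ and the level $h$. Let $M\ge5$ and let $Y\subseteq V_M^*$ be a rational subspace. Put
\[
Y^-=Y|_{V_{M-1}}+xY\subseteq V_{M-1}^*,\qquad Y^+=\{\la\in V_{M+1}^*:\ \la|_{V_M}\in Y,\ x\la\in Y\}.
\]
Then $\dim Y^-+\dim Y^+=2\dim Y$ and $\chi(Y^-)+\chi(Y^+)\ge2\chi(Y)-O(1)$.
\end{lemma}

\begin{proof}
Let $J=Y^\perp$. By Lemma \ref{lm:lat}(c) and \eqref{eq:det},
\[
\chi(Y)=h\dim J-\log\det J-Mh+t+b+O(1).
\]
The annihilator of $Y^+$ is $J+xJ$, and the annihilator $J'$ of $Y^-$ satisfies $xJ'=J\cap xJ$. Multiplication by $x$ changes determinants by bounded factors. It remains to apply Lemma \ref{lm:lat}(c) to $J$ and $xJ$.
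\end{proof}

The next lemma is a simple case of Kronecker's theory of pencils.

\begin{lemma}\label{lm:chain}
Let $x$ act linearly on a vector space, and let $Y$ be a subspace of finite dimension $j\ge1$ which contains no non-zero invariant subspace. Then $\dim(Y+xY)\ge j+1$. If equality holds, then $Y$ has a basis of the form $y,xy,\dots,x^{j-1}y$.
\end{lemma}

\begin{proof}
The inequality holds because $Y$ is not invariant. Suppose that equality holds and $j\ge2$. Then $Y'=\{\la\in Y:x\la\in Y\}$ has dimension $j-1$. By the inequality for $Y'$ we have $Y'+xY'=Y$, and we conclude by induction.
\end{proof}

Finally we construct a comparison function.

\begin{lemma}\label{lm:f}
There is a convex function $f$ of class $C^1$ on $[0,\frac87]$ with $f(\frac87)=0$ and $f(0)<1.01$ which has the following properties. If $\mu=-f'(v)$ and $\beta=1-\frac78v$, then $0<\mu\le1$ for $v<\frac87$, and
\begin{gather}
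v\mu^2\le f+2\beta,\label{eq:f1}\\
f+\beta\ge\mu\max\{2\beta-f,\ 1.01\beta-f+0.08v\},\label{eq:f2}\\
f+v-1\ge0.0034+\tfrac{15}4\big(\sqrt v-0.895\big)_+^2 .\label{eq:f3}
\end{gather}
\end{lemma}

\begin{proof}
For $0\le\mu\le1$ put $\varphi=\max\{\mu^2,\mu/5\}$, $\Delta=\varphi+\mu+\frac74$ and
\[
I(\mu)=\int_0^\mu\frac{d\nu}{\Delta(\nu)},\qquad v=\frac{2e^{I(\mu)}}{\Delta},\qquad f=v\Big(\varphi+\frac74\Big)-2 .
\]
Then $dv/d\mu=-v\varphi'/\Delta<0$ and $df/d\mu=-\mu\,dv/d\mu$. At $\mu=0$ we have $v=\frac87$ and $f=0$. This defines $f$ on $[v_1,\frac87]$, where $v_1=\frac8{15}e^{I(1)}$, with $f'=-\mu$. We have
\[
I(1)=\frac56\log\frac{199}{175}+\sqrt{\frac23}\arctan\frac{8\sqrt6}{51}=0.40662\ldots
\]
Hence $\ep_0=f(v_1)+v_1-1=\frac{15}4v_1-3$ lies between $0.0034$ and $0.0035$, and $\sqrt{v_1}<0.895$. For $v\le v_1$ put $f=1+\ep_0-v$, so that $\mu=1$. Now $f+2\beta\ge v\varphi$ everywhere, with equality for $v\ge v_1$. This gives \eqref{eq:f1}.

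We claim that $2f\ge\mu\beta$. For $v\ge v_1$ we have $\mu\varphi'/\Delta\ge\varphi/2$, so $\mu|dv/d\mu|\ge v\varphi/2\ge\beta$ and
\[
\frac{d}{d\mu}(2f-\mu\beta)=\frac98\,\mu\Big|\frac{dv}{d\mu}\Big|-\beta\ge0 .
\]
For $v\le v_1$ the function $2f-\beta$ decreases in $v$. The claim follows. It gives
\[
f+\beta-\mu(2\beta-f)\ge\tfrac12(1-\mu)(2-\mu)\beta\ge0 .
\]
Since $\mu v\le\min\{5,1/\mu\}(f+2\beta)$, it also gives
\[
f+\beta-\mu(1.01\beta-f+0.08v)\ge\big(1-0.71\mu-\min\{0.8,\,0.16/\mu\}\big)\beta\ge0 .
\]
This proves \eqref{eq:f2}.

The function $\Theta(s)=f(s^2)+s^2-1$ equals $\ep_0$ for $s^2\le v_1$. For $s^2>v_1$ we have $\Theta''=2(1-\mu)+4\Delta/\varphi'$. This equals $4+7/(2\mu)\ge\frac{15}2$ if $\mu>\frac15$, and is at least $35$ if $\mu<\frac15$. This proves \eqref{eq:f3}.
\end{proof}

\section{Proof of Theorem 3}

Suppose that the theorem fails for some $c$. We may take $\frac12\le c<\frac78$. Then for every integer $K$ there are $\xi$ and $n$ such that $\ka w_m^*(\xi)<cm$ for $n\le m\le Kn$. By monotonicity,
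\begin{equation}\label{eq:hyp}
\ka\big(w_m^*(\xi)+1\big)<cm+3n\qquad(1\le m\le Kn).
\end{equation}
We show that this is impossible when $K$ is large in terms of $c$.

\begin{statement}\label{st:basic}
Let $P\in\Z[x]$ be non-zero, of degree at most $m$, where $1\le m\le Kn$. Then
\begin{equation}\label{eq:hole}
d(P)\le(cm+3n)h(P)+O(1),\qquad|P'(\xi)|\ll|P(\xi)|\,H(P)^{(cm+3n)/\ka}.
\end{equation}
If $m\le Kn-3$, then also
\begin{equation}\label{eq:tau}
\tau(P)\le\big(\tfrac74m+12n\big)h(P)+O(1).
\end{equation}
\end{statement}

\begin{proof}
The roots $\al$ of $P$ satisfy $H(\al)\ll H(P)$, and $P'(\xi)/P(\xi)=\sum1/(\xi-\al)$. So \eqref{eq:hole} follows from \eqref{eq:hyp}.

The estimate \eqref{eq:tau} is essentially Wirsing's. By additivity it is enough to treat irreducible $P$ with $h=h(P)$ large. Put $D=(c(m+3)+3n)h$. By Dirichlet's principle there is a non-zero $Q\in\Z[x]$ of degree at most $m+3$ with $H(Q)\le H(P)/C$ and $\tau(Q)\ge(m+2)h-O(1)$. Here the constant $C$ is taken so large that $P$ cannot divide $Q$. If $\tau(P)\ge2D$, then Lemma \ref{lm:res} with $b=D'=D$ and $w=(m+2)h\le2D$ gives $(2m+4)h\le(2m+3)h+O(1)$, which is false. Hence $\tau(P)<2D$, and \eqref{eq:tau} follows.
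\end{proof}

We call $P\in\Lambda_N$ \emph{short} for the triple $(N,h,t)$ if $\|P\|_{t,0}\le e^h$. The next statement is the main step. In its principal case, which is \eqref{eq:alt2} with $u=0$, it says that $pq\ge\delta+2b$ up to a small error.

\begin{statement}\label{st:local}
Let $5\le N\le Kn$, $h>0$ and $(cN+3n)h\le D\le t$. Put $b=t-D$ and $\delta=\delta(N,h,t)$. Suppose that the short polynomials for $(N,h,t)$ have no common root, and let $q$ be the codimension of their span in $V_N$. Let $p$ satisfy $0<p\le h$ and $\delta(N-1,h,t)\le\delta+p$. Put
\[
E=2(\delta+b)-pq-4h .
\]
Then either $E\le O(1)$, or there is an integer $r\ge1$ with $rp\ge\delta+b-O(1)$ for which one of the following holds:
\begin{align}
E+rh&\le2b+O(1),\label{eq:alt1}\\
E+urh&\le\delta\big(N,(1-u)h,t-uD\big)+O(1)\quad\text{for some }u\in[0,1].\label{eq:alt2}
\end{align}
\end{statement}

\begin{proof}
Unless stated otherwise we use the norm $\|\cdot\|_{t,b}$ and the level $h$. Let $\delta_M$ be the corresponding value of $\delta$ for $\Lambda_M$.

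\emph{Step 1: raising the degree.} By \eqref{eq:hole}, every short polynomial satisfies $\|P\|_{t,b}\asymp\|P\|_{t,0}$. So for $\Lambda_N$ and $\Lambda_{N-1}$ the two norms give the same $\theta$ up to $O(1)$. By Lemma \ref{lm:lat}(a),
\[
\delta_N=\delta+b+O(1),\qquad\delta_{N-1}\le\delta_N+p+O(1).
\]
By Lemmas \ref{lm:lat}(b) and \ref{lm:convex}, the sequence $\delta_M$ is convex up to $O(1)$. Therefore
\begin{equation}\label{eq:incr}
\delta_{M-1}-\delta_M\le p+O(1)\qquad(N\le M\le2N).
\end{equation}

Let $C$ be a large constant. The lattices $\Lambda_M^*$, $N\le M\le2N$, have a bounded number of successive minima. So there is $h'$ with $h+C<h'\le h+O(1)$ such that none of these minima lies in $(e^{-h'},e^{-h'+C}]$. Let $Y(M)\subseteq V_M^*$ be spanned by the $\la\in\Lambda_M^*$ with $\|\la\|^*\le e^{-h'}$. Then $\chi(Y(M))=\delta_M+O(1)$. If $\la$ is one of these vectors, $P$ is short and $x^iP\in V_M$, then $\la(x^iP)$ is an integer of absolute value less than $1$. Thus $Y(M)$ annihilates all multiples of short polynomials in $V_M$. In particular $\dim Y(N)\le q$.

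Choose a non-zero short polynomial $A$, and a sum $B$ of boundedly many short polynomials which is coprime to $A$. Each form in $Y(M)$ extends uniquely to a form on $\R[x]$ vanishing on $A\,\R[x]$. So we may regard all the $Y(M)$ as rational subspaces of the $\R[x]$-module $(\R[x]/(A))^*$. By the choice of $h'$,
\begin{equation}\label{eq:module}
Y(M+1)+xY(M+1)\subseteq Y(M).
\end{equation}
An $x$-invariant subspace of $Y(N)$ annihilates the ideal $(A,B)$, and so is zero. Also $Y(2N-1)=0$, since $V_{2N-1}$ is spanned by multiples of short polynomials.

Let $k\ge0$ be the least integer with $\dim Y(N+k)-\dim Y(N+k+1)\le1$, and put $j=\dim Y(N+k)$. Then
\begin{equation}\label{eq:jk}
j+2k\le q,\qquad\delta_{N+k}\ge\delta+b-kp-O(1).
\end{equation}
If $j\le1$, then $Y(N+k+j)=0$ by Lemma \ref{lm:chain}, and \eqref{eq:incr} gives $\delta+b\le(k+j)p+O(1)$. Since $2(k+j)\le q+1$, we obtain $E\le O(1)$. From now on let $j\ge2$.

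\emph{Step 2: a single generator.} Apply Lemma \ref{lm:chain} to the rational points of $Y(N+k+1)$. Together with \eqref{eq:module} it shows that $Y(N+k)$ has a rational basis $y,xy,\dots,x^{j-1}y$. Put $r=j+k$. For $0\le i\le r+1$ let $Y_i=\{Uy:U\in V_i\}$, viewed as a subspace of $V_{N+r-i}^*$, and let $\chi_i=\chi(Y_i)$. Then $Y_j=Y(N+k)$ and $Y_r\subseteq Y(N)$. Since $Y(N)$ has no non-zero invariant subspace, $\dim Y_i=i$ for all $i\le r+1$, and $r<N$.

In the notation of Lemma \ref{lm:convex}, for $1\le i\le r$ we have $Y_i^-=Y_{i+1}$ and, by comparing dimensions, $Y_i^+=Y_{i-1}$. So $\chi_i$ is convex up to $O(1)$. Moreover $\chi_0=0$, $\chi_j=\delta_{N+k}+O(1)\ge-O(1)$, and $\chi_{j+1}-\chi_j\le p+O(1)$ by \eqref{eq:incr}. Hence, up to $O(1)$,
\begin{equation}\label{eq:chi}
\chi_j\le jp,\qquad\chi_\ka\ge\chi_j-jp,\qquad\chi_j\le\chi_r\le\delta+b .
\end{equation}
Put $z=jp-\chi_j+4h$ and $R=e^{z/\ka}\gg1$. From \eqref{eq:jk} and \eqref{eq:chi} we get $rp\ge\delta+b-O(1)$ and
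\begin{equation}\label{eq:E}
E\le2(\chi_j+kp)-(j+2k)p-4h+O(1)=\chi_j-z+O(1)\le\chi_r-z+O(1).
\end{equation}
If $z\ge b$, this gives \eqref{eq:alt2} with $u=0$. So we assume that $z<b$.

By Minkowski's first theorem and \eqref{eq:chi}, the space $Y_\ka$ contains a non-zero lattice vector $\tilde y$ with $\|\tilde y\|^*\ll Re^{-2h}$. Write $\tilde y=Ty$ with $T\in V_\ka$, and multiply $y$ by a real number so that $\|T\|=1$. As $T$ is real and has degree less than $\ka$, we have $|T(\xi)|\asymp1$.

\emph{Step 3: the unit ball of $Y_r$.} Let $\la=Uy$, $U\in V_r$, be any real vector of $Y_r$ with $\|\la\|^*\le1$. Then
\begin{equation}\label{eq:TU}
\la(TQ)=\tilde y(UQ)\qquad(Q\in V_{N-1}).
\end{equation}
We first show that $\|U\|\ll e^{2h}$. For integers $1\le s\le2N$ consider the B\'ezoutian
\[
Q_s(x)=\frac{A(s)B(x)-B(s)A(x)}{x-s}\in\Lambda_{N-1},\qquad\|Q_s\|_{t,b}\ll e^{2h}.
\]
The B\'ezout matrix of coprime polynomials is non-singular, so the coefficients of the powers of $s$ in $Q_s$ span $\R[x]/(A)$. Therefore $\tilde y(Q_s)$ is a non-zero polynomial in $s$ of degree less than $N$. It is a non-zero integer for at least $r$ of our values of $s$. If $U=U(s)+(x-s)U_1$, then $U_1\tilde y$ lies in $Y_r$ and annihilates $A$ and $B$. Hence
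\[
U(s)\,\tilde y(Q_s)=\tilde y(UQ_s)=\la(TQ_s)=O(e^{2h}),
\]
and the bound for $\|U\|$ follows by interpolation.

Write $\la$ and $\tilde y$ in the form \eqref{eq:dual}, with coefficients $\la_0,\la_1$ and $y_0,y_1$. The error terms on both sides of \eqref{eq:TU} are $O(R\|Q\|)$. Comparing the coefficients of $Q'(\xi)$ and $Q(\xi)$, we find
\[
\la_1T(\xi)=y_1U(\xi)+O(R),\qquad\la_0T(\xi)+\la_1T'(\xi)=y_0U(\xi)+y_1U'(\xi)+O(R).
\]
With $\zeta=U(\xi)/T(\xi)$ this gives
\begin{equation}\label{eq:prop}
\la_1=\zeta y_1+O(R),\qquad\la_0=\zeta y_0+O(Re^{b/\ka}).
\end{equation}
So all the pairs $(\la_0,\la_1)$ lie close to one line.

\emph{Step 4: changing the norm.} We shall choose a norm $\|\cdot\|'$ of the form \eqref{eq:gennorm} such that $|\la(P)|\ll\|P\|'$ for all $\la$ as in Step 3. For this norm $\det Y_r$ is at most a bounded multiple of its old value. Let $\delta'$ be the value of $\delta$ for $\Lambda_N$ with the new norm at level $(1-u)h$. Then Lemma \ref{lm:lat}(b) and \eqref{eq:E} give
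\begin{equation}\label{eq:new}
E+urh\le\delta'-z+O(1).
\end{equation}

Suppose first that $|y_0|<e^{b/\ka}|y_1|$, and put $\omega=y_0/y_1$. By \eqref{eq:prop}, $\la_0=\omega\la_1+O(Re^{b/\ka})$. So we may take
\[
L_1=\omega P(\xi)+P'(\xi),\quad X_1=e^{b/\ka},\qquad L_2=P(\xi),\quad X_2=Re^{b/\ka}.
\]
Take $u=1$. At level $0$ we have $\theta=0$, so $\delta'=2b+z+O(1)$ by \eqref{eq:det}. Now \eqref{eq:new} is \eqref{eq:alt1}.

Otherwise $y_1=\ep y_0$ for some $\ep\in\R(\xi)$ with $|\ep|\le e^{-b/\ka}$. By \eqref{eq:prop}, $\la_1=\ep\la_0+O(R)$. Define $u\in[0,1]$ by
\[
\max\{|\ep|,e^{-D/\ka}\}=e^{-(1-u)D/\ka}.
\]
We have $|\la_0|\le e^{t/\ka}$, and $|\ep\la_0|\ll e^{b/\ka}$ because $z<b$. Hence $|\la_0|\ll e^{(t-uD)/\ka}$, and we may take
\[
L_1=P(\xi)+\ep P'(\xi),\quad X_1=e^{(t-uD)/\ka},\qquad L_2=P'(\xi),\quad X_2=R .
\]
Let $P\in\Lambda_N$ satisfy $\|P\|'\le e^{(1-u)h-C'}$, where $C'$ is a large constant. By \eqref{eq:hole} we have $|\ep P'(\xi)|\le\frac12|P(\xi)|$, and so $\|P\|_{t-uD,0}\ll\|P\|'$. Thus the value of $\theta$ for the new norm is at most $\theta(N,(1-u)h,t-uD)+O(1)$. By Lemma \ref{lm:lat}(a) and \eqref{eq:det},
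\[
\delta'\le\delta\big(N,(1-u)h,t-uD\big)+z+O(1).
\]
Now \eqref{eq:new} gives \eqref{eq:alt2}.
\end{proof}

Let $N_0$ be an integer with $Kn/5\le N_0\le Kn-3$, let $h_0$ be large, and put $v_0=N_0h_0$. From now on $o(1)$ denotes a quantity which, once $h_0$ is large enough in terms of $\xi,n,c,K$, is bounded by a function of $c$ and $K$ alone that tends to $0$ as $K\to\infty$. For example, $nh_0=o(v_0)$ and $O(1)=o(h_0)$.

\begin{statement}\label{st:max}
If $K$ is large, then for all large $h_0$ there is a triple $(N,h,t)$ with $N\le N_0$, $h\le h_0$ and $0<t\le\frac78v_0$ whose short polynomials have a common root, and for which
\begin{equation}\label{eq:theta}
\theta(N,h,t)\ge\tfrac{15}4\big(\sqrt{Nh}-0.895\sqrt t\big)_+^2+0.0034\,t+0.09\big(\tfrac78v_0-t\big)-O(1).
\end{equation}
\end{statement}

\begin{proof}
Put $F(v,t)=tf(v/t)$ and $F(0,0)=0$, with $f$ from Lemma \ref{lm:f}. The function $F$ is convex on the cone $0\le\frac78v\le t$. Choose $(N,h,t)$ to maximize
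\[
\delta(N,h,t)-F(Nh,t)-0.09\big(\tfrac78v_0-t\big)
\]
on the compact set given by
\[
N\in\Z,\qquad 4\le N\le N_0,\qquad0\le h\le h_0,\qquad\tfrac78Nh\le t\le\tfrac78v_0 .
\]
The value at $(N_0,h_0,\frac78v_0)$ is non-negative, hence so is the maximum. Now \eqref{eq:theta} follows from \eqref{eq:RR} and \eqref{eq:f3}. In particular
\begin{equation}\label{eq:macro}
Nh\ge\theta(N,h,t)\ge0.002\,v_0,\qquad N\ge0.002\,N_0 .
\end{equation}

Suppose that the short polynomials have no common root. Write
\[
v=Nh,\qquad\delta=\delta(N,h,t),\qquad F=F(v,t),\qquad\mu=-f'(v/t),\qquad\beta=t-\tfrac78v .
\]
Note that $\delta\ge F$. We apply Statement \ref{st:local} with $D=(\frac78-\gamma)v$, where $\gamma=\frac12(\frac78-c)$. This is allowed for large $K$ by \eqref{eq:macro}, and it gives $b=\beta+\gamma v$.

Comparing the maximum with the value at $(N,h-\ep,t)$ and letting $\ep\to0$, we get $q\le N\mu$. Comparing it with the value at $(N-1,h,t)$, we see that we may take $p=h\bar\mu$, where
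\[
\bar\mu=-f'\big((N-1)h/t\big)=\mu+o(1),\qquad0<\bar\mu\le1 .
\]
By \eqref{eq:f1} we have $pq\le F+2\beta+o(v)$. Therefore
\begin{equation}\label{eq:Ebig}
E\ge\delta+2\gamma v-o(v),
\end{equation}
and the case $E\le O(1)$ does not occur.

Let $X=\max\{2\beta-F,\ 1.01\beta-F+0.08v\}$. By \eqref{eq:f2},
\[
\bar\mu\,rh\ge F+\beta+\gamma v-O(1)\ge\bar\mu X+\gamma v-o(v),
\]
so $rh\ge X+\frac12\gamma v$. With \eqref{eq:Ebig} this gives $E+rh\ge2b+\frac12\gamma v-o(v)$, which excludes \eqref{eq:alt1}.

For $0\le u\le1$ the triple $(N,(1-u)h,t-uD)$ belongs to our compact set, and
\[
\big((1-u)v,\ t-uD\big)=(1-u)(v,t)+u(0,b).
\]
By maximality and the convexity of $F$,
\[
\delta\big(N,(1-u)h,t-uD\big)\le\delta+u\big(f(0)b-F+0.09D\big)\le\delta+uX+1.01\gamma v .
\]
On the other hand $E+urh\ge\delta+uX+2\gamma v-o(v)$. This excludes \eqref{eq:alt2}, and we have a contradiction.
\end{proof}

We now estimate the common divisor of the short polynomials.

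\begin{statement}\label{st:G}
If $K$ is large, then for all large $h_0$ there are a non-zero $G\in\Z[x]$ and a number $w\in[\frac23,\frac78]$ such that $\tau(G)\ge wv_0$, and the numbers $g=\deg G/N_0$ and $\eta=h(G)/h_0$ satisfy
\begin{equation}\label{eq:G}
\tfrac13\le g<1,\qquad g\eta\le0.72\,w,\qquad g+\eta\le1.5\,w+0.3 .
\end{equation}
\end{statement}

\begin{proof}
Take the triple from Statement \ref{st:max} and write $\theta=\theta(N,h,t)$. Let the independent polynomials $P_1,\dots,P_l$ realize those minima $e^{\ell_i}$ of the norm $\|\cdot\|_{t,0}$ which do not exceed $e^h$. Then $l\ge\theta/h\ge0.002N_0$. Let $G$ be their primitive greatest common divisor, so that $1\le\deg G<N$, and write $P_i=GQ_i$. We normalize later; for the moment put
\[
g=\deg G,\qquad\eta=h(G),\qquad w=\min\{t,\tau(G)\},\qquad t'=t-w,
\]
and let $\sigma^2=g\eta$ and $\rho^2=(N-g)(h-\eta)_+$, with $\sigma,\rho\ge0$. By Lemma \ref{lm:height},
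\[
\log\|Q_i\|_{t',0}=\ell_i-\eta+O(1).
\]
In particular $\eta\le h+O(1)$. We claim that, up to $o(v_0)$,
\begin{equation}\label{eq:four}
w\le\tfrac74\sigma^2,\qquad\tfrac{64}9\theta\le\sigma^2,\qquad t'\le\tfrac54\rho^2,\qquad\theta+\tfrac47t'\le\rho^2 .
\end{equation}

The first inequality is \eqref{eq:tau}.

For the second, adjoin to $Q_1,\dots,Q_l$ the $g$ polynomials $x^iQ_1$ of degrees $N-g,\dots,N-1$. The resulting family is independent, and $h-\ell_1\ge\theta/l$. Hence
\[
\theta(N,h,t')\ge\theta+l\eta+g(\eta+\theta/l)-O(1).
\]
On the other hand $\theta(N,h,t')\le\theta+w+O(1)$, by \eqref{eq:RR} and the monotonicity of $\delta$ in $t$. With \eqref{eq:tau} this gives
\[
l\eta+g\theta/l\le\tfrac34g\eta+12n\eta+O(1).
\]
Here $n=o(l)$, and $g\theta/l\ge0.002h_0$ by \eqref{eq:macro}. So the last two terms can be absorbed on the left. It follows that $\sigma>0$ and $(2-o(1))\sigma\sqrt\theta\le\frac34\sigma^2$, as required.

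For the third, take $Q_1$ and a non-zero bounded integer combination of the $Q_i$ coprime to it. Both have $\tau\ge t'-o(v_0)$ and $d\le\frac78\rho^2+o(v_0)$. Up to $o(v_0)$, either $t'\le\frac78\rho^2$, or Lemma \ref{lm:res} gives $\min\{2t',3t'-\frac74\rho^2\}\le2\rho^2$. In each case the third inequality holds.

For the fourth, \eqref{eq:tau} applied to $Q_1$ gives $\frac47t'\le(N-g)(\ell_1-\eta)+o(v_0)$. Also $l\le N-g$, so $\theta\le(N-g)(h-\ell_1)$. We add these two estimates.

Now divide $N,g$ by $N_0$, divide $h,\eta$ by $h_0$, and divide $t,t',w,\theta,\sigma^2,\rho^2$ by $v_0$. All these quantities are bounded. If the statement failed for arbitrarily large $K$, we could pass to a limit in which \eqref{eq:theta} and \eqref{eq:four} hold with no error terms. The bounds $g<1$ and $w\le\frac78$ hold by construction. So it is enough to derive the remaining bounds, with strict inequalities, from the error-free system.

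Put $v=Nh\le1$, $a=(\sqrt v-0.895\sqrt t)_+$ and $\psi(t)=0.0034t+0.09(\frac78-t)$. Then
\[
\theta\ge\tfrac{15}4a^2+\psi(t)>0,\qquad\sigma+\rho\le\sqrt v,\qquad g+\eta\le N+h-2\rho\le1+v-2\rho .
\]
We first show that $w$ is close to $t$. From $a\le\frac2{\sqrt{15}}\sqrt\theta$ and $t\le\theta/0.0034$ we get
\[
\sigma+\sqrt{0.8t'}\le\sqrt v\le0.895\sqrt t+a\le\sqrt{0.8t}+\tfrac8{15}\sqrt\theta\le\sqrt{0.8t}+\tfrac15\sigma .
\]
Since $\sigma>0$, this gives $t>t'$ and $(\sqrt t-\sqrt{t'})^2\ge\frac45\sigma^2\ge\frac{16}{35}(t-t')$. Hence $\sqrt{t'/t}\le\frac{19}{51}$, and $w\ge0.86t$.

Define positive numbers $S$ and $S'$ by
\[
S^2=\tfrac{11}{15}\psi(w),\qquad S'^2=\tfrac{11}{15}\big(\psi(t)+\tfrac47t'\big)\ge S^2+0.35t'.
\]
We have $\rho^2\ge\frac{15}4a^2+\frac{15}{11}S'^2$, so $\rho\ge a+S'$ by the Cauchy--Schwarz inequality. Also $v\le0.802t+2a$. Therefore
\[
\sigma\le0.895\sqrt t-S',\qquad g+\eta\le1+0.802t-2S'.
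\]
Since $\sigma^2\ge\frac47w$ and $w\ge0.86t$, the first of these gives $S\le S'\le0.21\sqrt w$. Hence $S'-S\ge0.8t'/\sqrt w$. As $\sqrt t-\sqrt w\le t'/(2\sqrt w)$ and $w<1$, we may replace $t,S'$ by $w,S$:
\begin{equation}\label{eq:last}
\sigma\le0.895\sqrt w-S,\qquad g+\eta\le1+0.802w-2S .
\end{equation}

The function $S=S(w)$ is decreasing and concave, with $S(\frac23)>0.124$, $S(\frac78)>0.046$ and $S\ge0.049\sqrt w$. The first inequality in \eqref{eq:last} gives $g\eta\le0.846^2w<0.72w$. With $\sigma^2\ge\frac47w$ it also gives $S<0.14\sqrt w$, which forces $w>\frac23$. Then $g\ge g\eta\ge\frac47w>\frac13$. Finally, the convex function $1+0.802w-2S(w)$ is less than $1.5w+0.3$ at $w=\frac23$ and at $w=\frac78$, and so also between these points.
\end{proof}

To finish the proof we use Statement \ref{st:G} twice. First take $N_0=Kn-3$ and let $h_0\to\infty$. We obtain polynomials $G$ of a fixed degree $m$, with $\frac13N_0\le m<N_0$, such that $\tau(G)\to\infty$ and $m\,h(G)\le0.72\,\tau(G)$. There must be infinitely many irreducible $P\in\Z[x]$ with
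\[
1\le\deg P\le m,\qquad\tau(P)\ge\tfrac{11}8\,m\,h(P).
\]
Otherwise additivity would give $\tau(G)\le\frac{11}8m\,h(G)+O(1)\le0.99\,\tau(G)+O(1)$. By \eqref{eq:tau}, such a polynomial of large height satisfies $\frac74\deg P+12n\ge\frac{11}8m$. So $\deg P\ge Kn/5$ if $K$ is large.

Take such a $P$ of large height, and apply Statement \ref{st:G} with $N_0=\deg P$ and $h_0=h(P)$. The new polynomial $G$ has smaller degree than $P$, so they have no common root. By \eqref{eq:hole} and \eqref{eq:G},
\[
d(P)\le\tfrac78v_0,\qquad\tau(P)\ge\big(\tfrac78+\tfrac12\big)v_0,\qquad d(G)\le\big(0.63w+o(1)\big)v_0,\qquad\tau(G)\ge wv_0 .
\]
Lemma \ref{lm:res} now gives
\[
\min\{2w,\ 1.37w+0.5,\ w+1\}\le g+\eta+o(1)\le1.5w+0.3+o(1).
\]
For $\frac23\le w\le\frac78$ the left-hand side exceeds $1.5w+0.3$ by at least $\frac1{30}$. Hence \eqref{eq:hyp} cannot hold for large $K$, and Theorem \ref{th:main} is proved.

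\begin{thebibliography}{99}

\bibitem{BS21}
D.~Badziahin, J.~Schleischitz, \emph{An improved bound in Wirsing's problem}, Trans. Amer. Math. Soc. 374 (2021), 1847--1861.

\bibitem{Bug04}
Y.~Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge Tracts in Mathematics 160, Cambridge University Press, 2004.

\bibitem{Cas59}
J.W.S.~Cassels, \emph{An introduction to the geometry of numbers}, Springer, Berlin, 1959.

\bibitem{DS67}
H.~Davenport, W.M.~Schmidt, \emph{Approximation to real numbers by quadratic irrationals}, Acta Arith. 13 (1967), 169--176.

\bibitem{DS69}
H.~Davenport, W.M.~Schmidt, \emph{Approximation to real numbers by algebraic integers}, Acta Arith. 15 (1969), 393--416.

\bibitem{Dix26}
A.B.~Dixit, \emph{On the $p$-adic Wirsing problem}, arXiv:2608.17686 (2026).

\bibitem{Gra84}
D.R.~Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984), 600--634.

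\bibitem{Kok39}
J.F.~Koksma, \emph{\"Uber die Mahlersche Klasseneinteilung der transzendenten Zahlen und die Approximation komplexer Zahlen durch algebraische Zahlen}, Monatsh. Math. Phys. 48 (1939), 176--189.

\bibitem{KV18}
A.~Kudin, D.~Vasilyev, \emph{Counting real algebraic numbers with bounded derivative of minimal polynomial}, arXiv preprint (2018).

\bibitem{Lau03}
M.~Laurent, \emph{Simultaneous rational approximation to the successive powers of a real number}, Indag. Math. 14 (2003), 45--53.

\bibitem{Poe24}
A.~Po\"els, \emph{On uniform polynomial approximation}, J. \'Ec. polytech. Math. 11 (2024), 769--807.

\bibitem{Poe25}
A.~Po\"els, \emph{On approximation to a real number by algebraic numbers of bounded degree}, Ann. of Math. (2) 201 (2025), no.~1, 307--330.

\bibitem{Spr69}
V.G.~Sprind\v zuk, \emph{Mahler's problem in metric number theory}, Transl. Math. Monogr. 25, Amer. Math. Soc., Providence, RI, 1969.

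\bibitem{Tis00}
K.I.~Tishchenko, \emph{On approximation to real numbers by algebraic numbers}, Acta Arith. 94 (2000), no.~1, 1--24.

\bibitem{Tsi07}
K.I.~Tsishchanka, \emph{On approximation of real numbers by algebraic numbers of bounded degree}, J. Number Theory 123 (2007), 290--314.

\bibitem{Wir61}
E.~Wirsing, \emph{Approximation mit algebraischen Zahlen beschr\"ankten Grades}, J. Reine Angew. Math. 206 (1961), 67--77.

\end{thebibliography}
\end{document}
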